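# Profinite group actions on mod 2 cohomology manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Hilbert–Smith problem for cohomology manifolds over the field with two elements. The $p$-adic integers act faithfully on a connected mod 2 cohomology manifold if and only if $p$ is odd and $2$ has odd order modulo $p$. Thus $\mathbb Z_2$, $\mathbb Z_3$ and $\mathbb Z_5$ have no such actions, while $\mathbb Z_7$ acts freely on a three-dimensional example. More generally, we determine up to passage to open subgroups which profinite groups can act. The obstruction is a mod 2 degree for Hermitian complexes of sheaves, and the examples come from surgery on links.

## 1 Introduction

The Hilbert–Smith conjecture asserts that a locally compact group acting faithfully on a connected manifold is a Lie group. It reduces to showing that the group $\mathbb Z_p$ of $p$-adic integers has no faithful action. Pardon [Pa] proved this for 3-manifolds, and a recent preprint of OpenAI [OA] proves it for topological manifolds of every dimension.

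The early work of Yang [Y] and Bredon–Raymond–Williams [BRW] was cohomological, and the conjecture was stated at that time for generalized manifolds as well [RW]. In that setting the coefficients matter. Smith theory for $p$-groups takes place among cohomology manifolds over $\mathbb F_p$, so it is natural to ask whether $\mathbb Z_p$ can act on one of these. The proof in [OA] does not address this question. It uses Euclidean charts and signatures of real forms, and a mod 2 cohomology manifold need have neither.

This paper settles the problem for the coefficient field $\mathbb F_2$ and every $p$. The answer is arithmetic.

**Definition 1.** A prime $p$ is *exceptional* if it is odd and $2$ has odd multiplicative order modulo $p$. The first exceptional primes are $7, 23, 31, 47$.

**Theorem 2.** *The group $\mathbb Z_p$ acts faithfully on some connected mod 2 cohomology manifold if and only if $p$ is exceptional.*

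In particular, the mod $p$ form of the conjecture is true for $p=2$. We make no claim about coefficient fields of odd characteristic. Theorem 2 is a special case of the following two results.

**Theorem 3.** *A profinite group acting faithfully on a connected mod 2 cohomology manifold has an open subgroup whose order is divisible only by exceptional primes.*

**Theorem 4.** *Every second countable profinite group whose order is divisible only by exceptional primes acts freely on a connected mod 2 cohomology 3-manifold.*

The obstruction is a degree with values in $\mathbb F_2$, defined for self-dual complexes of sheaves. For a Hermitian local system of rank one it is the ordinary mod 2 degree. For odd nonexceptional $p$, a character of order $p$ is Hermitian over a finite field of characteristic 2, and supplies such a sheaf.

The group $\mathbb Z_2$ has no nontrivial characters in characteristic 2. We therefore pass to the dense subgroup $\mathbb Z$ and use a character of order three, which does not extend to $\mathbb Z_2$. The resulting local system on the mapping torus is acyclic over the orbit space, and this forces its degree to vanish.

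For exceptional primes the nontrivial characters occur in hyperbolic pairs, and they can be removed by surgery.

Several ideas are taken from earlier work. Splitting the direct image along an orbit map into characters, and taking Witt classes of the summands, is the method of [OA]; its antecedents include [Wo] and [RaW]. Our control categories are a sheaf version of those of Pedersen–Weibel [PW] and Carlsson–Pedersen [CP], built with the convolution of Kashiwara–Schapira [KS2]. The normalization of the degree is an analogue of the oddness of Quinn's local index [Q]. The examples combine homology surgery [CS, GL] with Kirby's immersion trick [K] and an inverse limit in the spirit of [RW, BFMW].

Section 2 fixes conventions for sheaves with duality. Section 3 shows that their bounded $L$-groups do not change under extension of $\mathbb F_2$. Section 4 uses this and a Wu class to define the degree. Theorem 3 is proved in Section 5. Theorem 4 is proved in Section 6, which does not use Sections 3–5.

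## 2 Poincaré sheaves

All spaces are locally compact, Hausdorff and second countable, and actions are jointly continuous. Cohomology is sheaf cohomology, with coefficients in $\mathbb F_2$ unless others are shown.

We consider sheaves only on spaces of finite cohomological dimension over $\mathbb F_2$. A *sheaf* is an object of the bounded derived $\infty$-category, and all functors are derived. We use the language of Poincaré $\infty$-categories from [C1, C2].

Let $k$ be a finite field of characteristic 2 with an involution, possibly trivial. For a sheaf $F$ of $k$-vector spaces on $X$, put
$$
DF=\mathcal Hom(\bar F,\omega_X),\qquad Q(F)=\hom_k\bigl(\Gamma_c(X;F\otimes_k\bar F),k\bigr)^{hC_2},
$$
where $C_2$ acts by transposition and conjugation. Write $D_dF=(DF)[-d]$. A *form of dimension $d$* is an element $\varphi\in\pi_dQ(F)$. It has an adjoint $\varphi_\sharp\colon F\to D_dF$.

**Definition 5.** The pair $(F,\varphi)$ is *Poincaré* if $\varphi_\sharp$ is an equivalence. The sheaf $F$ is *tame* if $H^*(C';F)\to H^*(C;F)$ has finite image whenever $C,C'$ are compact and $C\subset\operatorname{int}C'$.

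**Lemma 6.** *Suppose that each compact neighborhood $C'$ of each point contains a compact neighborhood $C$ of that point for which $H^*(C';F)\to H^*(C;F)$ has finite image. Then $F$ is tame.*

*Proof.* This is Wilder's argument; compare [B, II.17]. Only finitely many degrees occur, and we induct upwards on the degree $j$. Fix $C'$. Call a compact set $A\subset \operatorname{int}C'$ good if $H^j(C';F)\to H^j(A_1;F)$ has finite image for some compact neighborhood $A_1$ of $A$. Points are good.

Let $A,B$ be good, with neighborhoods $A_1,B_1$. Choose compact neighborhoods $A_2\subset\operatorname{int}A_1$ and $B_2\subset\operatorname{int}B_1$. A subspace of finite codimension in $H^j(C';F)$ vanishes on $A_1$ and $B_1$. By Mayer–Vietoris, its restriction to $A_1\cup B_1$ comes from $H^{j-1}(A_1\cap B_1;F)$. That group has finite image in $H^{j-1}(A_2\cap B_2;F)$ by induction. So $A\cup B$ is good, and hence every compact subset of $\operatorname{int}C'$ is good. ∎

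**Example 7.** A *mod 2 cohomology $n$-manifold* is a space $M$ which, over $\mathbb F_2$, is finite-dimensional, is cohomologically locally connected, and has the local homology of $\mathbb R^n$ [B, V.16]. Its orientation sheaf is locally constant, hence constant. Equivalently, $M$ is finite-dimensional, its constant sheaf is tame, and there is a class $[M]\in H_n^{BM}(M)$ inducing $\mathbb F_2[n]\simeq\omega_M$. We write $\int_M$ for evaluation on $[M]$.

A rank one $k$-local system on $M$ with a nondegenerate Hermitian pairing is tame and Poincaré of dimension $n$. By duality, $H^n_c(V)\to H^n_c(M)$ is onto whenever the open set $V$ meets every component.

**Remark 8.** Open restriction and proper direct image commute with $D$. They preserve Poincaré sheaves, Lagrangians and tameness. Product with an open interval does the same and raises dimension by one.

For any $(F,\varphi)$, consider the restriction of $F\boxtimes(\mathbb F_2)_{[0,1]}$ to the two ends of $X\times[0,1]$. The fundamental chain of the interval gives a homotopy between the two pulled-back forms. If $F$ is Poincaré, this makes the cylinder a Lagrangian for the sum of its ends [KS1, 3.4.4]. The cylinder is tame if $F$ is, by Lemma 6.

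## 3 Bounded $L$-theory of sheaves

In this section the coefficients are a countable family $(k_i)_{i\in I}$ of fields with involution as above. A sheaf is a uniformly bounded family $F=(F_i)$. We define $D$ componentwise and put $Q(F)=\prod_i Q(F_i)$. The family is called tame if $\bigoplus_iF_i$ is tame over $\mathbb F_2$.

Give $\mathbb R^N$ the supremum metric. A *fan* is a union, possibly empty, of closed faces of the positive orthant. Let $Z^r$ be the closed $r$-neighborhood of a fan $Z$. If $\rho_r$ applies $t\mapsto\max(t-r,0)$ to each coordinate, then
$$Z^r=\rho_r^{-1}(Z)\cap[-r,\infty)^N.$$
Hence $(Z_1\cap Z_2)^r=Z_1^r\cap Z_2^r$. For fans $Z'\subset Z$, the inclusion $(Z,Z')\to(Z^r,Z'^r)$ is a proper homotopy equivalence, with inverse $\rho_r$.

Let $T_rF$ be the convolution of $F$ with the constant sheaf on $[-r,r]^N$. Its stalk at $y$ is the cohomology of $F$ on the closed $r$-ball about $y$. We have $T_rT_s=T_{r+s}$, and restriction to the origin gives compatible natural maps $\tau_r\colon T_rF\to F$. Call $F$ *torsion* if $\tau_r$ is zero on $F$ for some $r$.

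**Lemma 9.**

(a) *A locally finite sum of sheaves with vanishing global cohomology, and with supports of uniformly bounded diameter, is torsion.*

(b) *The cone of $\tau_r$ is torsion.*

(c) *The dual of a torsion sheaf is torsion.*

*Proof.* If $\Gamma(G)=0$ and the support of $G$ has diameter at most $r$, then $T_rG$ restricts to zero on that support. The map $\tau_r$ factors through this restriction, which proves (a). The cone in (b) is a convolution with a sheaf of this kind.

For (c), both $\hom(F,DT_rG)$ and $\hom(T_rF,DG)$ are dual to $\Gamma_c(\{|x-y|\le r\};F\boxtimes\bar G)$. On either side, $\tau_r$ is induced by restriction to the diagonal. Taking $F=DG$ shows that $\tau_r$ vanishes on $DG$ if it vanishes on $G$. ∎

Let $\mathcal D(Z)$ be the category of sheaves supported in some $Z^r$. For $Z'\subset Z$, let $\mathcal N$ be its thick subcategory generated by $\mathcal D(Z')$ and the torsion sheaves. Put $\mathcal D(Z,Z')=\mathcal D(Z)/\mathcal N$. By Lemma 9, $D$ descends to this quotient.

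Put $U_s=\mathbb R^N\setminus Z'^s$, and let $G^{r,s}$ be the extension by zero of $T_rG|_{U_s}$. These sheaves form an inverse system over $G$, and the cones of $G^{r,s}\to G$ lie in $\mathcal N$.

The exact functor $\operatorname{colim}_{r,s}\hom(G^{r,s},-)$ vanishes on $\mathcal N$. On $\mathcal D(Z')$ this follows from supports. On torsion sheaves it follows because $G^{r+t,s+t}\to G^{r,s}$ factors through $\tau_t$. The system therefore computes both maps in the quotient and the left Kan extension of $Q$:
$$
\hom_{\mathcal D(Z,Z')}(G,F)=\operatorname*{colim}_{r,s}\hom(G^{r,s},F),\qquad Q_{Z,Z'}(G)=\operatorname*{colim}_{r,s}Q(G^{r,s}).\tag{1}
$$
The functor $Q_{Z,Z'}$ is quadratic, with bilinear part $\hom_{\mathcal D(Z,Z')}(G,DF)$.

**Definition 10.** A *lattice sheaf* is a sum of skyscrapers in degree zero at points of $\mathbb Z^N$, such that the stalk of $\bigoplus_iF_i$ at each point is finite. Let $\mathcal B(Z,Z')$ be the idempotent completion of the stable subcategory of $\mathcal D(Z,Z')$ generated by lattice sheaves.

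Lattice sheaves are closed under $D$ and are reflexive. Thus $\mathcal B(Z,Z')$ is a small Poincaré $\infty$-category. We abbreviate its $L$-groups to $L_d(Z,Z')$, adding the coefficients when necessary.

**Lemma 11.**

(a) *Global sections identify $\mathcal B(\{0\},\emptyset)$ with $\bigoplus_i\operatorname{Perf}(k_i)$, with its homotopy symmetric structure.*

(b) *If $Z=Z'\cup C$, where $C$ is a face with $C\cap Z'=\partial C$, then $\mathcal B(C,\partial C)\simeq\mathcal B(Z,Z')$. Here $\partial C$ is the union of the proper faces of $C$.*

(c) *For $Z''\subset Z'\subset Z$, the category $\mathcal B(Z',Z'')$ is a full Poincaré subcategory of $\mathcal B(Z,Z'')$. The quotient embeds densely in $\mathcal B(Z,Z')$, and its Kan extended quadratic functor agrees with $Q_{Z,Z'}$.*

*Proof.* Part (a) follows from (1) and the acyclicity of cubes.

For (b), recall that $C^s\cap Z'^s=(\partial C)^s$. So for $G\in\mathcal D(C)$, the two versions of $G^{r,s}$ agree when $s$ is large compared with $r$. Every lattice sheaf near $Z$ is the sum of one near $C$ and one near $Z'$.

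The first assertion of (c) follows from (1). For a lattice sheaf $G$, let $G_s$ be its summand outside $Z'^s$. The cone of $G_s\to G$ lies in $\mathcal B(Z',Z'')$. By (1),
$$\operatorname{colim}_s\hom_{\mathcal D(Z,Z'')}(G_s,F)=0\qquad\text{for } F\in\mathcal D(Z').$$
The system $G_s$ therefore computes $\hom(G,-)$ and the Kan extension at $G$ for both localizations. Full faithfulness follows by exactness.

The cofiber of the comparison of quadratic functors vanishes on lattice sheaves, which are closed under sums. Its bilinear part thus vanishes on pairs of generators, and so everywhere. The cofiber is then exact, and hence zero. ∎

We need three general results.

1. Nonconnective $K$-theory takes a sequence as in Lemma 11(c) to a fiber sequence [BGT].
2. A dense stable subcategory whose $K_0$ surjects onto that of the ambient category is the whole category [T].
3. A duality-invariant thick subcategory of a Poincaré $\infty$-category gives a long exact sequence of $L$-groups, when the Verdier quotient carries the left Kan extended structure [C2, §4.4].

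**Proposition 12.** *For $Z''\subset Z'\subset Z$ there is a long exact sequence*
$$\cdots\to L_d(Z',Z'')\to L_d(Z,Z'')\to L_d(Z,Z')\to L_{d-1}(Z',Z'')\to\cdots.$$
*For a face $C\ne\{0\}$ we have $L_*(C,\emptyset)=0$. If $Z'\neq\emptyset$, then $\mathcal B(Z,Z')$ is generated by lattice sheaves without taking retracts.*

*Proof.* Let $t$ be translation by a standard basis vector $\nu\in C$. The sum $SF=\bigoplus_{j\ge0}t^jF$ is locally finite for $F\in\mathcal D(C)$, and preserves torsion sheaves and lattice sheaves. It defines a Poincaré endofunctor of $\mathcal B(C,\emptyset)$ with $S\simeq\mathrm{id}\oplus tS$.

The convolution of $F$ with the segment $[0,\nu]$ maps to both $F$ and $tF$, with torsion cones. Hence $t\simeq\mathrm{id}$, and $K(\mathcal B(C,\emptyset))=0$. It follows that
$$K(\mathcal B(C,\partial C))\simeq\Sigma K(\mathcal B(\partial C,\emptyset)).$$

Add faces one at a time and induct on their dimension, starting from Lemma 11(a). We find that every $K(\mathcal B(Z,Z'))$ is connective. We also find that $K_0=0$ when $Z'\ne\emptyset$, since only faces of positive dimension are then added. By result 2, no retracts are needed in this case, or in $\mathcal B(C,\emptyset)$.

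The vanishing of $K_{-1}$ shows, again by result 2, that the dense embedding in Lemma 11(c) is an equivalence. Result 3 gives the long exact sequence.

Finally, by Remark 8 the equivalence between $F$ and $tF$ respects forms. So $S=\mathrm{id}+S$ on $L_*(C,\emptyset)$, and these groups vanish. ∎

**Corollary 13.** *The natural maps*
$$L_d(Z,Z';\mathbb F_2)\to L_d(Z,Z';k),\qquad\bigoplus_iL_d(Z,Z';k_i)\to L_d(Z,Z';(k_i)_{i\in I})$$
*are isomorphisms.*

*Proof.* By Proposition 12, Lemma 11(b) and the five lemma, the same induction reduces us to the pair $(\{0\},\emptyset)$. The second assertion is then clear.

For the first, let $V\in\operatorname{Perf}(k)$ be Poincaré of dimension $d$. We have $\pi_dQ(\tau^{<d/2}V)=0$ for degree reasons. Surgery on this truncation leaves zero if $d$ is odd, and a nondegenerate Hermitian form on $H^{d/2}(V)$ if $d$ is even.

Every element of the fixed field of the involution is a square in that field. Such a form is therefore a sum of copies of $\langle1\rangle$ and an alternating form. Alternating forms and $\langle1,1\rangle$ are metabolic, and Euler characteristic modulo 2 is a cobordism invariant. So the $L$-group is zero for odd $d$, and is $\mathbb Z/2$ generated by $\langle1\rangle$ for even $d$, for every $k$. ∎

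**Proposition 14.** *The extension by zero of a tame sheaf on $Z\setminus Z'$ belongs to $\mathcal B(Z,Z')$. A tame Poincaré sheaf $F$ of dimension $d$ therefore defines a class $[F]\in L_d(Z,Z')$, which vanishes if $F$ has a tame Lagrangian.*

*Proof.* Write $F$ also for the extension. We show that it vanishes in the quotient of $\mathcal D(Z,Z')$ by the stable subcategory generated by lattice sheaves.

Suppose $G$ is supported in the unit ball about $y$. There are natural maps from $T_1G$ to $G$ and to the skyscraper $\Gamma(G)_y$. By Lemma 9(a) these become equivalences in $\mathcal D(Z,Z')$, and the same holds for locally finite sums of such sheaves.

For $0<\epsilon<1/2$, cover $\mathbb R^N$ by the closed cubes of radius $1/2+\epsilon$ about lattice points. The nerve is independent of $\epsilon$. The Čech resolution filters $F$ with $2^N$ layers, each a shifted sum of restrictions of $F$ to intersections $C_\sigma(\epsilon)$. Decreasing $\epsilon'$ to $\epsilon$ gives a filtered map covering the identity of $F$.

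On each layer this map is equivalent to a sum of maps of skyscrapers
$$\Gamma(C_\sigma(\epsilon');F)\to\Gamma(C_\sigma(\epsilon);F).$$
The terms for which $C_\sigma(\epsilon')$ meets $Z'$ form an object of $\mathcal D(Z')$. The remaining maps have finite image on cohomology. Their sum thus factors through a finite sum of shifted lattice sheaves.

The filtered map is therefore zero on every layer in the quotient. A composite of $2^N$ such maps is zero, so the identity of $F$ is zero there.

For the last assertion, note that extension by zero commutes with $D$ modulo sheaves supported on $Z'$. ∎

## 4 A mod 2 degree for Hermitian sheaves

We first work over the single field $\mathbb F_2$, where a form has a Wu class.

**Lemma 15.** *For $Z'\ne\emptyset$ and $d\ge1$ there is a homomorphism*
$$\operatorname{wu}\colon L_d(Z,Z';\mathbb F_2)\to H_d^{BM}(Z\setminus Z')$$
*such that $\operatorname{wu}[f_*\mathbb F_2]=f_*[Y]$ for every proper map $f\colon Y\to Z\setminus Z'$ from a mod 2 cohomology $d$-manifold.*

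*Proof.* Put $h(F)=\operatorname{colim}_sH^0(U_s;F)$. The argument for (1), applied to the constant sheaf $G=\mathbb F_2$, shows that $h$ vanishes on $\mathcal N$. It is thus a cohomological functor on $\mathcal D(Z,Z')$. Evaluation gives a natural pairing
$$h(D_dF)\otimes h(F)\to\operatorname{colim}_rH_d^{BM}(Z^r\setminus Z'^r)\cong H_d^{BM}(Z\setminus Z').$$

Let $\varphi$ be a form of dimension $d$ on a sheaf $F$. A class $x\in H_c^d(\mathbb R^N;F)$ is a map $\mathbb F_2[-d]\to\Gamma_c(F)$. Pulling back $\varphi$ along $x\otimes x$ gives an element of
$$\pi_0\hom(\mathbb F_2[-2d],\mathbb F_2[-d])^{hC_2}=H^d(C_2;\mathbb F_2)=\mathbb F_2.$$
This is additive in $x$, since the cross term is a transfer from $\pi_0(\mathbb F_2[d])=0$. We obtain a class
$$\sigma(\varphi)\in H^d_c(\mathbb R^N;F)^\vee=H^0(\mathbb R^N;D_dF),$$
natural in $(F,\varphi)$. By (1), this construction descends to a natural transformation $\sigma\colon\pi_dQ_{Z,Z'}(F)\to h(D_dF)$.

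If $\varphi$ is Poincaré in $\mathcal B(Z,Z')$, let $v\in h(F)$ be the class with $\varphi_\sharp v=\sigma(\varphi)$. Define
$$\operatorname{wu}(F,\varphi)=\langle\sigma(\varphi),v\rangle.$$
This is additive for orthogonal sums.

Suppose $\alpha\colon G\to F$ is a Lagrangian. Then $(D_d\alpha)\sigma(\varphi)=\sigma(\alpha^*\varphi)=0$. The fiber sequence $G\to F\to D_dG$ gives $v=\alpha v'$ for some $v'\in h(G)$. Hence
$$\operatorname{wu}(F,\varphi)=\langle(D_d\alpha)\sigma(\varphi),v'\rangle=0,$$
and $\operatorname{wu}$ is defined on $L_d$.

For $F=f_*\mathbb F_2$, the equivariant square of $x\in H^d_c(Y)$ is $\sum_j\operatorname{Sq}^j(x)\,t^{d-j}$, where $t$ generates $H^1(C_2)$. Thus
$$\sigma(\varphi)(x)=\int_Y\operatorname{Sq}^0x=\int_Yx.$$
So $v=1$, and $\operatorname{wu}(F,\varphi)=f_*[Y]$. ∎

Corollary 13 allows us to transport this invariant to any $k$.

**Theorem 16.** *Let $m\geq1$. To each tame Poincaré sheaf $F$ of dimension $m$ over $k$ on $X$, and each $u\in H_c^m(X)$, one can assign $\deg(F,u)\in\mathbb F_2$. It depends only on $u$ and the isometry class of $F$, and has the following properties.*

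(a) *If $u$ is the image of $u'\in H_c^m(V)$ for an open set $V\subset X$, then $\deg(F,u)=\deg(F|_V,u')$.*

(b) *If $X$ is a mod 2 cohomology $m$-manifold, then $\deg(k_X,u)=\int_Xu$.*

(c) *For $i\geq1$, let $F_i$ be a tame Poincaré sheaf of dimension $m$ over $k_i$ on $X_i$. Let $g_i\colon X_i\to Y$ be proper, where $Y$ may be infinite-dimensional. Suppose that the groups $H^*(g_i^{-1}C;F_i)$, for compact $C\subset Y$, lie in a range of degrees independent of $i$ and $C$. Suppose also that for each compact pair $C\subset\operatorname{int}C'$ the map*
$$H^*(g_i^{-1}C';F_i)\to H^*(g_i^{-1}C;F_i)$$
*is zero for all but finitely many $i$. Then, for each $u\in H_c^m(Y)$, we have $\deg(F_i,g_i^*u)=0$ for all but finitely many $i$.*

*Proof.* Triangulate $K(\mathbb F_2,m)$ with base vertex $*$. Represent $u$ by a pointed map $f\colon X^+\to P$ from the one-point compactification to a finite subcomplex.

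Place the vertices of $P$ at the standard basis vectors of $\mathbb R^N$. Let $Z$ be the cone on $P$, and let $Z'$ be the ray through $*$. The map
$$f^{-1}(P\setminus *)\times(0,\infty)\to(P\setminus *)\times(0,\infty)=Z\setminus Z'$$
is proper. The direct image of $F\boxtimes(\mathbb F_2)_{(0,\infty)}$ is tame and Poincaré of dimension $m+1$. Define $\deg(F,u)$ to be the image of its class under
$$L_{m+1}(Z,Z';k)\cong L_{m+1}(Z,Z';\mathbb F_2)\xrightarrow{\operatorname{wu}}H^{BM}_{m+1}(Z\setminus Z')=\tilde H_m(P)\to\tilde H_m(K(\mathbb F_2,m))=\mathbb F_2.$$

Enlarging $P$ does not change this element. Indeed, direct image along a coordinate inclusion preserves torsion sheaves, lattice sheaves and forms, and commutes with extension of scalars and with $\operatorname{wu}$.

Two choices of $f$ are homotopic in some finite subcomplex. Restrict the cylinder of Remark 8 to the complement of the preimage of $*$ under the homotopy, multiply by $(0,\infty)$, and take the direct image. This gives a tame Lagrangian for the sum of the two sheaves. So the degree is well defined.

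For (a), represent $u$ by a composite $X^+\to V^+\to P$. Part (b) follows from Lemma 15.

For (c), represent $u$ by $f\colon Y^+\to P$, and use $fg_i^+$ for every $i$. The resulting family of sheaves on $Z\setminus Z'$ is uniformly bounded. It is tame by Lemma 6, applied to product neighborhoods. It therefore defines a class in $L_{m+1}(Z,Z';(k_i))$. By Corollary 13, only finitely many components of this class are nonzero. ∎

**Corollary 17.** *Let $X$ be a mod 2 cohomology $m$-manifold, and let $F$ be tame and Poincaré of dimension $m$. If $F$ is isometric to $k_V$ on an open set $V$ meeting every component, then $\deg(F,u)=\int_Xu$ for all $u$.*

*Proof.* Every $u$ comes from $H^m_c(V)$. Apply (a) and (b). ∎

## 5 Obstructions to profinite actions

Let a profinite group $G$ act faithfully on a connected mod 2 cohomology $n$-manifold $M$. We may assume $n\ge1$. Evaluation on a countable dense subset shows that $G$ is second countable.

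We have $M=\lim M/H$ over the open subgroups $H$. By continuity of cohomology, there are an open subgroup $G_0$ and a class $u\in H_c^n(M/G_0)$ with
$$\int_M\pi^*u=1,\qquad\pi\colon M\to M/G_0.\tag{2}$$
Continuity also shows that each cohomology class of a compact invariant subset is fixed by an open subgroup. We prove Theorem 3 by treating the prime 2 and the odd primes separately.

### 5.1 The prime 2

**Proposition 18.** *If $A\subset G$ is a nontrivial procyclic pro-2 group, then $H_c^n(M/A)\to H_c^n(M)$ is zero.*

*Proof.* Let $g$ be a topological generator, and put $M'=M\setminus M^A$ and $X=M'/A$. Stabilizers in $M'$ lie in the subgroup $A^2$ of index two. So $M'/A^2\to X$ is a double cover; let $a\in H^1(X)$ be its class.

Let $T$ be the mapping torus of $g$ on $M'$. It is a mod 2 cohomology $(n+1)$-manifold, with a proper map $q\colon T\to X$. The double cover pulls back to the mapping torus of $g^2$. Hence $q^*a$ is the pullback of the generator of $H^1(S^1)$, and is dual to the fiber $M'$. For $y\in H_c^n(X)$ this gives
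$$\int_Tq^*(a\smile y)=\int_{M'}y,\tag{3}$$
where on the right $y$ is pulled back to $M'$.

Give $\mathbb F_4$ its nontrivial involution, and let $\lambda$ be a primitive cube root of unity. Since $\lambda\bar\lambda=1$, the local system on $S^1$ with monodromy $\lambda$ is Hermitian. Let $\Lambda$ be its pullback to $T$. It is trivial on $M'\times(0,1)$, so Corollary 17 identifies (3) with $\deg(\Lambda,q^*(a\smile y))$.

For compact $C\subset X$, the set $q^{-1}C$ is the mapping torus of a compact invariant set $\tilde C\subset M'$. Each class in $H^*(\tilde C;\mathbb F_4)$ is killed by $g^{2^j}-1=(g-1)^{2^j}$ for some $j$. Thus $g-\lambda^{\pm1}$ is invertible on this group, and the Wang sequence gives
$$H^*(q^{-1}C;\Lambda)=0.$$
Theorem 16(c), applied to the constant sequence $F_i=\Lambda$, shows that (3) vanishes. Hence $H^n_c(X)\to H^n_c(M)$ is zero.

As $M$ is connected and $M'$ is nonempty, $H_c^n(M')\to H_c^n(M)$ is onto. Also $H_c^{n+1}(M')=0$, so $H_c^n(M^A)=0$. The exact sequence of the closed subset $M^A\subset M/A$ now shows that $H_c^n(X)\to H_c^n(M/A)$ is onto. ∎

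By (2), the group $G_0$ contains no such $A$. Its order is therefore odd.

### 5.2 Odd primes

Let $p$ be odd and not exceptional. Then $-1$ is a power of 2 modulo $p$. So $k=\mathbb F_2(\mu_p)$ has an involution inverting $\mu_p$.

**Lemma 19.** *Let $A\subset G$ be a nontrivial procyclic pro-$p$ group, with orbit map $\pi_A\colon M\to X=M/A$. Let $\chi\colon A\to\mu_p$ be a nontrivial character. Then $X$ is a connected mod 2 cohomology $n$-manifold with $\int_X=\int_M\pi_A^*$. The $\chi$-eigensheaf $F\subset\pi_{A*}k$ is tame and Poincaré, and $\deg(F,y)=\int_Xy$ for every $y\in H^n_c(X)$.*

*Proof.* The fibers of $\pi_A$ are profinite, so $\pi_{A*}k$ is an ordinary sheaf. Its stalks are the locally constant functions on orbits. Finite quotients of $A$ have odd order, so averaging defines projections onto eigensheaves.

Averaging also splits $H^*_c(V)\to H^*_c(\pi_A^{-1}V)$ for every open $V\subset X$. Thus $X$ is finite-dimensional, and $\pi_{A*}k$ is tame and Poincaré.

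The form is pointwise Hermitian multiplication followed by the $A$-invariant functional $\int_M$. Since $\chi\bar\chi=1$, the $\chi$-eigensheaf is an orthogonal summand. It is therefore tame and Poincaré. The same argument applies to the invariant summand of $\pi_{A*}\mathbb F_2$, which is the constant sheaf. This proves the assertion about $X$.

A point not fixed by $A$ has stabilizer in $A^p=\ker\chi$. Over a small neighborhood $V$ of its image, $M/A^p\to X$ is a trivial $p$-sheeted cover. There $F$ is generated by a function with values in $\mu_p$, which gives an isometry $F|_V\cong k_V$. Corollary 17 completes the proof. ∎

*Proof of Theorem 3.* Suppose the conclusion fails. Choose a decreasing neighborhood basis $G_1,G_2,\ldots$ of open subgroups of $G_0$. Each $G_i$ contains a nontrivial procyclic pro-$p_i$ group $A_i$, with $p_i$ odd and not exceptional.

Let $F_i$ be the sheaf on $X_i=M/A_i$ supplied by Lemma 19, with field $k_i$ and character $\chi_i$. Let $g_i\colon X_i\to M/G_0$ be the projection. By (2),
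$$\deg(F_i,g_i^*u)=1\quad\text{for every }i.$$

For compact $C\subset M/G_0$, the group $H^*(g_i^{-1}C;F_i)$ is the $\chi_i$-eigenspace of $H^*(\pi^{-1}C)\otimes k_i$. It lies in degrees $0,\ldots,n$.

If $C\subset\operatorname{int}C'$, the image of $H^*(\pi^{-1}C')\to H^*(\pi^{-1}C)$ is finite. It is therefore fixed pointwise by $G_i$ for large $i$, and then its $\chi_i$-eigenspace is zero. This contradicts Theorem 16(c). ∎

## 6 Actions at the exceptional primes

### 6.1 A periodic 3-manifold

Fix a finite group $\Gamma$ whose order is divisible only by exceptional primes. Put $\Pi=\mathbb Z^3\times\Gamma$ and $R=\mathbb F_2[\Pi]$, with involution $\bar g=g^{-1}$. Homology with coefficients in $R$ means the mod 2 homology of the $\Pi$-cover.

**Proposition 20.** *The group $\Pi$ acts freely, properly and cocompactly, preserving orientation, on a mod 2 acyclic 3-manifold $W$.*

The proof requires three lemmas.

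**Lemma 21.** *There is a splitting $R=R_0\times R_+\times R_-$ with $R_0=\mathbb F_2[\mathbb Z^3]$, in which the involution exchanges $R_+$ and $R_-$. Each of these two rings is a product of matrix rings over Laurent polynomial rings over finite fields.*

*Proof.* The algebra $\mathbb F_2[\Gamma]$ is semisimple, so it suffices to show that no nontrivial simple module is self-dual. Simple modules correspond to orbits of irreducible characters under the Galois automorphism $\phi\colon\zeta\mapsto\zeta^2$ of the $|\Gamma|$-th cyclotomic field. By hypothesis $\phi$ has odd order.

If $\bar\chi=\phi^j\chi$, then $\phi^{2j}\chi=\chi$, and hence $\bar\chi=\chi$. A group of odd order has no nontrivial real irreducible character. ∎

Let $Y$ be a closed connected oriented 3-manifold with a surjection $\pi_1Y\to\Pi$. Consider a framed link whose $r$ components lie in the kernel. Let $E$ be its exterior, and put $P=H_1(E;R)$. Choosing lifts of the components gives meridians and longitudes $m_i,\ell_i\in P$.

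Surgery on the link produces a manifold whose group still surjects onto $\Pi$, and whose first homology over $R$ is $P/(\ell_1,\ldots,\ell_r)$. We write $P_0,P_\pm$ for the components of $P$.

**Lemma 22.** *For any Hermitian matrix $b$ over $R$, one can change $Y$ and the link so that $P$ and the meridians are unchanged, while $\ell_i$ is replaced by $\ell_i+\sum_jb_{ij}m_j$.*

*Proof.* First suppose $b_{ij}=\bar x_ix_j$ for some $x\in R^r$. Band together meridian discs along suitable disjoint arcs to obtain an embedded disc $\Delta\subset Y$ whose boundary $c$ represents $\sum_jx_jm_j$ in $P$.

Let $E_c$ be the exterior of $c$ in $E$, and let $m_c,\ell_c$ be the meridian and the longitude given by $\Delta$. Counting intersections with lifts of $\Delta$ defines a map $H_1(E_c;R)\to R$ sending $m_c$ to 1. It splits the exact sequence
$$R\,m_c\to H_1(E_c;R)\to P\to0.$$
In the resulting decomposition $H_1(E_c;R)=P\oplus R$, we have
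$$m_j=(m_j,0),\qquad\ell_i=(\ell_i,\bar x_i),\qquad\ell_c=\Bigl(\sum_jx_jm_j,\,0\Bigr).$$
Filling along $\ell_c+m_c$ identifies $m_c$ with $\sum_jx_jm_j$. This has the required effect.

Every Hermitian matrix is a sum of matrices of this form. Indeed, $\Pi$ has no element of order two, so diagonal entries are sums of $1$ and elements $g+g^{-1}$. The vectors $e_i$, $e_i+ge_j$ and $(1+g)e_i$ therefore suffice. Iterate the construction. ∎

**Lemma 23.** *If the link generates $H_1(Y;R)$, then $P_+$ is free of rank $r$ over $R_+$.*

*Proof.* The hypothesis implies that the $m_i$ and $\ell_i$ generate $P$. Let $V$ be a simple right $R_+$-module, regarded as a local system over its endomorphism field. Its dual $V^*$ is a simple $R_-$-module.

Since $H_0(E;R_\pm)=0$, we have $H_1(E;V)=V\otimes_RP$, and likewise for $V^*$. In particular, $H_1(\partial E;V^*)\to H_1(E;V^*)$ is onto. It follows that
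$$H_1(E,\partial E;V^*)\cong H_0(\partial E;V^*)=(V^*)^r.$$
By duality, $\dim H_2(E;V)=r\dim V$. The groups $H_0(E;V)$ and $H_3(E;V)$ vanish, and $\chi(E)=0$. So
$$\dim V\otimes_RP=r\dim V.$$

Under Morita equivalence, each component of $P_+$ is thus a finitely generated module over a Laurent polynomial ring, with constant fiber dimension at closed points. Such a module is projective. Finitely generated projective modules over Laurent polynomial rings over fields are free [S]. The displayed dimension gives rank $r$. ∎

*Proof of Proposition 20.* Let $Y$ be the connected sum of $T^3$ with one lens space for each generator of $\Gamma$, having the order of that generator. Then $\pi_1Y$ surjects onto $\Pi$. The lens spaces have odd order, so the $\mathbb Z^3$-cover of $Y$ is mod 2 acyclic.

The module $H_1(Y;R)$ is finitely generated, since $R$ is noetherian. Choose a framed link with $r$ components generating it. Add $r$ split, zero-framed unknots. Their meridians $m_{r+1},\ldots,m_{2r}$ generate a new free summand of $P$, and their longitudes are zero. We now apply Lemma 22, choosing $b$ separately over $R_0$ and $R_+$.

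Over $R_0$, acyclicity shows that $P_0$ is free on the meridians. The longitudes are given by the equivariant linking matrix $c$, which is Hermitian. Take $b_0=c+1$. The new longitudes then equal the meridians.

Over $R_+$, Lemma 23 provides $r$ generators
$$\sum_{i=1}^r(\alpha_{ji}m_i+\beta_{ji}\ell_i),\qquad1\le j\le r,$$
for the module of the original link. The matrix $b_+$ may be chosen arbitrarily, with $b_-$ its conjugate transpose. Choose it so that the new longitudes are
$$\ell_i+m_{r+i}\quad(1\le i\le r),\qquad\sum_{i=1}^r(\alpha_{ji}m_i+\beta_{ji}m_{r+i})\quad(1\le j\le r).$$
These generate the enlarged module $P_+$.

Surgery now gives a closed oriented manifold $Y'$ with $H_1(Y';R_0)=H_1(Y';R_+)=0$. Its $\mathbb Z^3$-cover is connected and has one end, so its $H^1_c$ vanishes. By duality that cover is mod 2 acyclic.

For each simple $R_+$-module $V$, the groups $H_j(Y';V)$ vanish for $j=0,1,3$. Since $\chi(Y')=0$, they also vanish for $j=2$. By duality all homology with coefficients in $V^*$ vanishes too. The finite projective complexes $C_*(Y';R_\pm)$ are therefore acyclic. Let $W$ be the $\Pi$-cover of $Y'$. ∎

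### 6.2 Pullback along immersions

Choose a simplicial classifying map $Y'\to T^3$. It lifts to a proper map $w\colon W\to\mathbb R^3$ which is $\mathbb Z^3$-equivariant and $\Gamma$-invariant.

Both simplicial chain complexes are finite free resolutions of $\mathbb F_2$ over $\mathbb F_2[\mathbb Z^3]$. So $w_\#$ has an equivariant homotopy inverse $e$, and there is an equivariant homotopy $h$ with
$$1+ew_\#=\partial h+h\partial.\tag{4}$$
By equivariance, $e$ and $h$ move supports a bounded distance, measured in $\mathbb R^3$. The equivalence also shows that $w$ is an isomorphism on $H^3_c$, so it has degree one modulo 2.

Let $\iota\colon X\to\mathbb R^3$ be a local homeomorphism. For $\delta>0$ put
$$X'=\{(x,y)\in X\times W:\iota(x)=\delta w(y)\}.$$
The projection $X'\to W$ is a local homeomorphism, so $X'$ is a 3-manifold. The other projection $q\colon X'\to X$ is proper, $\Gamma$-invariant, and locally of degree one modulo 2.

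For open $V\subset X$, the Poincaré dual of $q_*$ is a left inverse to $q^*$ on compactly supported cohomology. This gives a splitting, natural in $V$,
$$H_c^*(q^{-1}V)=H_c^*(V)\oplus N(V),$$
in which $N(V)$ is identified with $\ker\bigl(H_{3-*}(q^{-1}V)\to H_{3-*}(V)\bigr)$.

**Lemma 24.** *Fix a metric on $X$, a compact set $C\subset X$ and $\epsilon>0$. For sufficiently small $\delta$, the map $N(V)\to N(V')$ is zero whenever $V\subset C$ and $V'$ contains the $\epsilon$-neighborhood of $V$.*

*Proof.* After rescaling by $\delta$, the simplices have size $O(\delta)$, and $e,h$ move supports by $O(\delta)$. For small $\delta$, the triangulations, the operators and identity (4) therefore lift through local inverses of $\iota$ near $C$.

Let $z$ be a cycle over $V$ whose image bounds in $V$. In the union of the closed simplices meeting $V$ and its preimage, we may take $z$ to be simplicial and write $q_\#z=\partial y$. Then $z=\partial(hz+ey)$. For small $\delta$, uniformly in $V$, all these chains lie over the $\epsilon$-neighborhood of $V$. ∎

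### 6.3 The inverse limit

*Proof of Theorem 4.* Embed the given group as a closed subgroup of $\prod_{j\geq0}\Gamma_j$, where each $\Gamma_j$ is one of its finite quotients. It suffices to treat this product.

We construct 3-manifolds $X_j$, starting with $X_0=\mathbb R^3$, and proper maps $q_j\colon X_{j+1}\to X_j$. The group $\prod_{i<j}\Gamma_i$ will act freely on $X_j$, with orientable quotient having no compact component. We give each $X_j$ a metric so that the maps $q_j$ do not increase distances.

Suppose $X_j$ is constructed. Let $C_j$ be the preimage of the closed ball of radius $j+2$ about $0\in X_0$. Choose $0<\epsilon_j\le1$, no larger than its predecessors, so that the $2\epsilon_j$-ball about each point of $C_j$ lies in an open 3-cell of diameter less than $1/(j+1)$.

Every connected noncompact orientable 3-manifold immerses in $\mathbb R^3$ [Wh]. Applying this to the quotient gives an invariant local homeomorphism $X_j\to\mathbb R^3$. Let $X_{j+1}$ be the pullback of Section 6.2 for $\Gamma_j$, with $\delta$ chosen by Lemma 24 for $C_j$ and $\epsilon_j$.

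The group $\prod_{i\le j}\Gamma_i$ acts freely on $X_{j+1}$. The quotient maps by a local homeomorphism to $W/\Gamma_j$, which is connected, noncompact and orientable. It is therefore orientable and has no compact component, and the induction continues.

Put $M=\lim X_j$, with proper surjections $p_j\colon M\to X_j$. The product $\prod\Gamma_j$ acts freely on $M$. For $V\subset X_j$ open, write $V_l$ for its preimage in $X_l$. Continuity of cohomology gives a natural splitting
$$H_c^*(p_j^{-1}V)=H_c^*(V)\oplus\bigoplus_{l\ge j}N_l(V_l).\tag{5}$$
The fundamental classes of the $X_j$ define $\int\colon H^3_c(M)\to\mathbb F_2$. It vanishes on the summands $N_l$, and is onto on every nonempty open set. Continuity also shows that $M$ has cohomological dimension at most three.

Suppose $V\subset C_j$ and $V'$ contains its $\epsilon_j$-neighborhood. Then Lemma 24 applies to $V_l\subset V'_l$ for every $l\ge j$. So the map
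$$H_c^*(p_j^{-1}V)\to H_c^*(p_j^{-1}V')\tag{6}$$
kills all the summands $N_l$ in (5). If $V'$ is a 3-cell, (6) is therefore zero outside degree three, and factors through $\int$ in degree three.

Given $x\in M$ and large $j$, take $V$ to be the open $\epsilon_j$-ball about $p_j(x)$, and take $V'$ to be the 3-cell chosen above. The sets $p_j^{-1}V'$ form a neighborhood basis of $x$. Hence the inverse system $H^*_c(U)$, over neighborhoods $U$ of $x$, is pro-isomorphic through $\int$ to $\mathbb F_2$ in degree three.

It follows that $\int$ induces an equivalence $\mathbb F_2[3]\simeq\omega_M$. In particular $H^i(U)=H_c^{3-i}(U)^\vee$, so the duals of the maps (6) verify the condition of Lemma 6. Thus $M$ is a mod 2 cohomology 3-manifold.

Finally, apply (6) with $j=0$ to the open balls $V\subset V'$ of radii 1 and 2 about the origin. Its image in degree three is one-dimensional. So the invariant set $p_0^{-1}V$ lies in a single component of $M$. That component is invariant, and carries the required free action. ∎
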